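# Schoen's volume conjecture up to dimension seven, and negatively curved manifolds with no negatively curved Einstein metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions $3\le n\le7$ we prove a sharp volume inequality, with its equality case, for maps from manifolds with scalar curvature at least $-n(n-1)$ to negatively curved Einstein manifolds. In these dimensions it gives Schoen's hyperbolic volume conjecture and Mostow rigidity for Einstein metrics of negative sectional curvature. Combined with the exotic branched covers of Farrell and Ontaneda, it gives arbitrarily pinched negatively curved manifolds of dimensions 6 and 7 that carry no negatively curved Einstein metric.

## 1. Introduction

Manifolds in the statements below are smooth, closed and connected. "Negatively curved" refers to sectional curvature.

Farrell and Ontaneda [FO] change the smooth structure of a Gromov–Thurston branched cover inside a wide collar, far from the branch locus. This gives two pinched negatively curved manifolds and a homotopy equivalence that is not homotopic to a diffeomorphism. No structure satisfying Mostow rigidity can exist on both. We apply this idea to a question they do not consider:

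> Does every negatively curved manifold admit a negatively curved Einstein metric?

To do so we need Mostow rigidity for such metrics. We deduce it from a volume inequality, whose proof occupies most of the paper. The inequality also contains, for $n\le 7$, Schoen's conjecture [S]: on a hyperbolic manifold $(N^n,h)$, every metric $g$ with $\operatorname{scal}_g\ge-n(n-1)$ has $\operatorname{vol}(g)\ge\operatorname{vol}(h)$.

### Previous results

Schoen's conjecture follows from Gauss–Bonnet for $n=2$ and from Perelman's work for $n=3$ (see [A]). For $n\ge4$, Besson, Courtois and Gallot proved it for $g$ near $h$ [BCG1], and under the stronger hypothesis $\operatorname{Ric}_g\ge-(n-1)g$ [BCG2]. The entropy bound used in [BCG2] fails under a scalar curvature hypothesis [KSX]. LeBrun [L] proved the analogue for complex hyperbolic surfaces. Recent work such as [R1, R2] proves variants and still states the general case as a conjecture.

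Negatively curved Einstein metrics are locally rigid [K]. Uniqueness of the Einstein metric is known on real and complex hyperbolic 4-manifolds [BCG2, L]. Fine–Premoselli [FP] for $n=4$, and Hamenstädt–Jäckel [HJ] for $n\ge4$, constructed negatively curved Einstein metrics on certain Gromov–Thurston manifolds. Uniqueness of Einstein metrics on Gromov–Thurston manifolds is conjectured in [H]. For higher-dimensional hyperbolic manifolds it is asked in [HJ].

### New results

Call $(N^n,h)$ *admissible* if either $\sec_h\le-1$, or $\operatorname{Ric}_h=-(n-1)h$ and $\sec_h<0$.

**Theorem A.** *Let $3\le n\le7$. Let $(M^n,g)$ and $(N^n,h)$ be oriented, with $\operatorname{scal}_g\ge-n(n-1)$ and $N$ admissible. If $f_0:M\to N$ has nonzero degree, then*
$$\operatorname{vol}(M,g)\ge|\deg f_0|\operatorname{vol}(N,h).$$
*If equality holds, every harmonic map homotopic to $f_0$ is a Riemannian covering.*

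**Corollary B.** *Schoen's conjecture holds for $3\le n\le7$, with equality only if $g$ is isometric to $h$. In these dimensions every negatively curved Einstein metric realizes the Yamabe invariant.*

**Corollary C.** *For $3\le n\le7$, every homotopy equivalence between negatively curved Einstein $n$-manifolds with the same Einstein constant is homotopic to an isometry.*

**Theorem D.** *Let $n\in\{6,7\}$ and $\eta>0$. There are $n$-manifolds with sectional curvature in $[-1-\eta,-1+\eta]$ that admit no negatively curved Einstein metric. They can be chosen to satisfy either of the following:*

1. *They are not homotopy equivalent to a locally symmetric space.*
2. *They are homeomorphic to a hyperbolic manifold and have a double cover diffeomorphic to a hyperbolic manifold.*

I do not obtain these statements for $n\ge8$, where Proposition 3.1 fails. Corollary C answers the uniqueness questions of [H, HJ] only among negatively curved Einstein metrics.

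### Method

We minimize a regularization of $\int|df|_*$, where $|\cdot|_*$ is the sum of the singular values. On surfaces this energy is associated with minimal Lagrangian maps [TV, BMS]. We add a small quadratic penalty, as in total variation denoising [ROF]. The regularization is chosen so that a smooth upper bound for the Jacobian satisfies an exact Bochner identity. As the regularization is removed, the source curvature in this identity becomes the scalar curvature.

We use admissibility through $\sec_h<0$, $\operatorname{Ric}_h\le-(n-1)h$, and the following inequality. For an orthonormal basis $v_j$ of $T_yN$, put $k_{jk}=-\sec(v_j,v_k)$. Then for $\ell_j>0$,
$$\sum_{j\ne k}k_{jk}\ell_j\ell_k\ge n(n-1)\Big(\prod_j\ell_j\Big)^{2/n}.\tag{1.1}$$
This is the weighted AM–GM inequality, using either $k_{jk}\ge1$ or $\sum_{k\ne j}k_{jk}=n-1$. Since $n\ge3$, equality forces all $\ell_j$ to be equal.

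## 2. A Bochner identity

Fix $\varepsilon>0$. Let $Z$ be a linear map between Euclidean $n$-spaces, with singular values $\lambda_1\ge\dots\ge\lambda_n\ge0$. Define the following smooth functions of $Z$:
$$H=(\varepsilon^2+Z^TZ)^{1/2},\quad A=\varepsilon H^{-1},\quad S=ZH^{-1},\quad P=Z(\varepsilon+H)^{-1},\quad\Theta=\log\det(\varepsilon+H).$$
Note that $|\det Z|\le e^\Theta$. The singular values of $H,A,S,P$ are
$$\mu_j=\sqrt{\varepsilon^2+\lambda_j^2},\qquad c_j=\frac{\varepsilon}{\mu_j},\qquad s_j=\frac{\lambda_j}{\mu_j},\qquad p_j=\frac{\lambda_j}{\varepsilon+\mu_j}.$$
They satisfy
$$c_j^2+s_j^2=1,\qquad s_j=(1+c_j)p_j,\qquad p_js_j=1-c_j,\qquad p_j^2=\frac{1-c_j}{1+c_j}.$$

Let $f:M\to N$ be smooth, $Z=df$, and $X=\operatorname{div}P$. The map
$$U=(A,S):TM\to TM\oplus f^*TN$$
is an isometric embedding of vector bundles.

At a given point choose orthonormal bases with $Ze_j=\lambda_jv_j$. We never differentiate these bases. Put $K_{jk}=\sec_g(e_j,e_k)$ and
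$$W=\sum_{j\ne k}k_{jk}\,s_j\lambda_j\,s_k\lambda_k\ge0,$$
$$Q=\sum_{j,k}\langle(\nabla_kU)e_j,(\nabla_jU)e_k\rangle-|\operatorname{div}U|^2+2\langle\operatorname{div}S,X\rangle .$$
For fixed $Z$, the expression $Q$ is a quadratic form in $\nabla df$.

**Proposition 2.1.**
$$2\operatorname{div}(A\nabla\Theta)=Q+2\langle S,\nabla X\rangle+\sum_{j\ne k}(1-c_jc_k)K_{jk}+W.\tag{2.1}$$

*Proof.* Let $\tau=U^T\operatorname{div}U$. Since $U^T\nabla_jU$ is skew,
$$-2\tau_k=\sum_j\big(\langle Ue_j,(\nabla_jU)e_k\rangle-\langle Ue_k,(\nabla_jU)e_j\rangle\big).$$
Take the divergence. The second derivatives of $U$ contribute
$$\sum_{j,k}\langle Ue_j,([\nabla_k,\nabla_j]U)e_k\rangle=\sum_{j\ne k}\big(K_{jk}-c_jc_kK_{jk}+s_js_k\lambda_j\lambda_kk_{jk}\big).$$
Hence
$$-2\operatorname{div}\tau=Q-2\langle\operatorname{div}S,X\rangle+\sum_{j\ne k}(1-c_jc_k)K_{jk}+W.$$
It remains to prove
$$\tau=S^TX-A\nabla\Theta.\tag{2.2}$$

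Write $f^i_{jk}=\langle\nabla df(e_j,e_k),v_i\rangle$, which is symmetric in $j,k$. The vectors $T_i=(c_ie_i,s_iv_i)$ and $N_i=(-s_ie_i,c_iv_i)$ form an orthonormal basis of $TM\oplus f^*TN$. The numbers $\alpha_{ijk}=\langle(\nabla_kU)e_j,T_i\rangle$ are skew in $i,j$. Differentiating $UH=(\varepsilon I,Z)$ and using the symmetry of $\nabla_kH$ gives
$$\alpha_{ijk}=\frac{s_if^i_{jk}-s_jf^j_{ik}}{\mu_i+\mu_j},\quad(\nabla_kH)_{ij}=\frac{\lambda_if^i_{jk}+\lambda_jf^j_{ik}}{\mu_i+\mu_j},\quad\langle(\nabla_kU)e_j,N_i\rangle=\frac{c_if^i_{jk}}{\mu_j}.\tag{2.3}$$

Fix $i$ and abbreviate $c=c_i$, $s=s_i$, $p=p_i$. For every $j$, including $j=i$, put
$$x_j=f^i_{jj},\qquad y_j=f^j_{ij},\qquad \xi_j=\frac{cx_j}{\mu_j},\qquad\eta_j=\frac{cy_j}{\mu_j},$$
$$E_j=\frac{x_j-pp_jy_j}{\mu_i+\mu_j},\qquad G_j=p_j\eta_j .$$
Differentiate $Z=P(\varepsilon+H)$ and use $p\lambda_i=\mu_i-\varepsilon$:
$$\langle(\nabla_jP)e_j,v_i\rangle=\frac1{\varepsilon+\mu_j}\Big(x_j-p\,\frac{\lambda_ix_j+\lambda_jy_j}{\mu_i+\mu_j}\Big)=E_j.$$
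Also $\nabla_i\Theta=\sum_jp_jy_j/\mu_j$. Thus
$$\bar E:=\sum_jE_j=X_i,\qquad\bar G:=\sum_jG_j=c\,\nabla_i\Theta.\tag{2.4}$$
Finally,
$$\alpha_{ijj}=sE_j-G_j,\qquad\xi_j=(c+c_j)E_j+pG_j.\tag{2.5}$$
The first identity uses $(1-c)\mu_j+c(\mu_i+\mu_j)=\varepsilon+\mu_j$. The second uses $c+c_j=c(\mu_i+\mu_j)/\mu_j$. Since $\tau_i=\sum_j\alpha_{ijj}$, equations (2.4) and (2.5) give (2.2). ∎

## 3. Positivity of the quadratic form

**Proposition 3.1.** *Let $3\le n\le7$. There is $C_0=C_0(n)$ such that*
$$Q\ge-C_0\Big(\frac{\mu_1}{\varepsilon}|X|^2+\langle A\nabla\Theta,\nabla\Theta\rangle\Big).\tag{3.1}$$
*Moreover, $Q>0$ at any point where $X=0$, $\nabla\Theta=0$ and $\nabla df\ne0$.*

*Proof.* Constants in this proof depend only on $n$. By (2.3), the first sum in $Q$ equals
$$\sum_{i,j,k}\Big(\alpha_{ijk}\alpha_{ikj}+\frac{c_i^2(f^i_{jk})^2}{\mu_j\mu_k}\Big).$$

**Step 1: three distinct indices.** Take the indices to be $1,2,3$. Put $\beta_3=\alpha_{123}$, $\beta_1=\alpha_{231}$, $\beta_2=\alpha_{312}$. The $\alpha$-terms contribute $-2\sigma$, where $\sigma=\beta_1\beta_2+\beta_2\beta_3+\beta_3\beta_1$. By (2.3),
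$$\mu_1(\beta_2+\beta_3)+\mu_2(\beta_1+\beta_3)+\mu_3(\beta_1+\beta_2)=0.$$
If $\sigma>0$, then $(\beta_1+\beta_2)(\beta_1+\beta_3)=\beta_1^2+\sigma>0$, and likewise cyclically. The three brackets would then have the same strict sign, which is impossible. So $\sigma\le0$. Including the squares, the terms with distinct indices are positive definite in the corresponding $f^i_{jk}$.

The rest of $Q$ is $\sum_iq_i$, where in the notation of §2
$$q_i=\sum_j(\alpha_{ijj}^2+\xi_j^2)+\sum_{j\ne i}\frac{2c_j}{c}\eta_j^2-\tau_i^2-\nu^2+2(s\tau_i+c\nu)\bar E,\qquad\nu=\sum_j\xi_j .$$

Let $I^*=\{j\ne i:c_j\ge\frac12\}$. We always have $\eta_j^2\ge G_j^2$, and $\eta_j^2\ge3G_j^2$ for $j\in I^*$. Hence $q_i\ge q^\flat$, where $q^\flat$ is obtained by replacing the sum involving $\eta_j^2$ with
$$\sum_{j\ne i}\frac{2c_j}{c}G_j^2+\frac1c\sum_{j\in I^*}G_j^2 .$$
By (2.5), $q^\flat$ is a quadratic form in $(E,G)$. These variables satisfy $G_i=sE_i$, because $\alpha_{iii}=0$. We claim that for some $\kappa>0$,
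$$q^\flat\ge\kappa c\,|(E,G)|^2\qquad\text{when }\bar E=\bar G=0.\tag{3.2}$$

**Step 2: reduction to the vertices of a cube.** Assume $\bar E=\bar G=0$. Then $\tau_i=0$ and $\nu=\sum_jc_jE_j$. Expanding (2.5) gives
$$q^\flat=q\big((c_j)_{j\ne i}\big)+\frac1c\sum_{I^*}G_j^2,$$
where for $d\in[0,1]^{n-1}$ we set
$$\begin{aligned}q(d)={}&(1+c)^2E_i^2-\Big(cE_i+\sum_{j\ne i}d_jE_j\Big)^2\\&+\sum_{j\ne i}\Big[(1+2cd_j+d_j^2)E_j^2-2p(1-d_j)E_jG_j+\Big(1+p^2+\frac{2d_j}c\Big)G_j^2\Big].\end{aligned}$$
The terms $d_j^2E_j^2$ cancel, so $q$ is affine in each $d_j$ separately. Thus $q((c_j))$ is a convex combination of the values of $q$ at the vertices of the cube. The vertex $\mathbf 1_{I^*}$ has weight at least $2^{1-n}$.

**Step 3: the vertices.** At a vertex let $I_a=\{j\ne i:d_j=a\}$ and $r_a=|I_a|$ for $a=0,1$. Then $r_0+r_1\le6$. For $m\in\{2,3\}$ define
$$D_m=(1+c)^2E_i^2+\sum_{I_0}\big[(E_j-pG_j)^2+G_j^2\big]+\sum_{I_1}\Big[2(1+c)E_j^2+\frac mcG_j^2\Big].$$
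This is at least a fixed positive multiple of $|(E,G)|^2$. Put $z=cE_i+\sum_{I_1}E_j$. Then
$$q(d)\ge D_2-z^2,\qquad q(d)+\frac1c\sum_{I_1}G_j^2\ge D_3-z^2 .$$
From $\sum_j(E_j-pG_j)=0$ and $E_i-pG_i=cE_i$ we get a second expression,
$$z=-\sum_{I_0}(E_j-pG_j)+p\sum_{I_1}G_j .$$
Apply Cauchy–Schwarz to the two expressions for $z$. They involve disjoint sets of squares in $D_m$, so
$$D_m\ge\Big(\frac1{B_0}+\frac1{B_1}\Big)z^2,\qquad B_0=r_0+\frac{r_1cp^2}m,\qquad B_1=\frac{c^2}{(1+c)^2}+\frac{r_1}{2(1+c)}.$$
(If $B_0=0$ then $z=0$, and there is nothing to estimate.)

Put $b=c/(1+c+c^2)\ge c/3$. Then
$$cp^2\le c(1-c)\le\min(b,\tfrac14),\qquad\frac1{B_1}\ge\frac{2(1+b)}{\max(r_1,2)}.$$
With $r_0\le6-r_1$ this gives:

| $r_1$ | lower bound for $1/B_0+1/B_1$ |
|---|---|
| $\le2$ | $1+b$ |
| $3$ | $\frac1{3+3b/m}+\frac{2(1+b)}3\ge1+\frac b2$ |
| $4$ | $\frac1{2+4b/m}+\frac{1+b}2\ge1+b\left(\frac12-\frac1m\right)$ |
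| $5$ | $\frac8{13}+\frac25=\frac{66}{65}$ |
| $6$ | $\frac43$ |

Every entry is at least $1$ for $m=2$, and at least $1+c/65$ for $m=3$. Therefore $D_2-z^2\ge0$ and $D_3-z^2\ge cD_3/66$. Use the second bound at the vertex $\mathbf 1_{I^*}$ and the first at all other vertices. This proves (3.2).

**Step 4: removing the constraints.** Within the space $\{G_i=sE_i\}$, write $(E,G)=w+w'$, where $w$ has $\bar E=\bar G=0$ and $|w'|\le C(|\bar E|+|\bar G|)$.

If $c>\frac12$, take $w'$ supported on a single index $j\ne i$. If $c\le\frac12$, take $w'$ with $G_i=\bar G$, $E_i=\bar G/s$, and $E_j=\bar E-\bar G/s$ for one $j\ne i$, all other entries being zero.

The only coefficients of $q^\flat$ that are unbounded as $c\to0$ multiply $G_j^2$ with $j\ne i$. So in both cases
$$q^\flat\ge\kappa c|w|^2-C|w||w'|-C|w'|^2\ge-\frac{C_0}c(\bar E^2+\bar G^2).$$
Sum over $i$ and use (2.4) to obtain (3.1).

Finally, suppose $X=0$, $\nabla\Theta=0$ and $Q\le0$. By Step 1 and (3.2), the $f^i_{jk}$ with distinct indices vanish, and for each $i$ we have $q_i=0$ and $(E,G)=0$. Then $\xi_j=0$ and $0=q_i=\sum_{j\ne i}2c_j\eta_j^2/c$. Thus all $x_j,y_j$ vanish, and $\nabla df=0$. ∎

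*Remark.* For $n=8$ take $r_0=3$, $r_1=4$, $G=0$, $E_i=0$, $E_j=-\frac13$ on $I_0$ and $E_j=\frac14$ on $I_1$. Then $q\to-\frac16$ as $c\to0$. The same dimension threshold occurs in the slicing argument of [BHJ].

## 4. Solving the equation

Assume the hypotheses of Theorem A. By [ES] there is a harmonic map homotopic to $f_0$. Let $u$ be any such map, and put $L=n\max\|du\|_{\rm op}>0$.

Fix a lift $u:\tilde M\to\tilde N$. We consider smooth maps $f:\tilde M\to\tilde N$ equivariant under the same homomorphism. They descend to maps homotopic to $f_0$. All target distances and exponential maps refer to $\tilde N$. Set
$$V=-\exp_f^{-1}u,\qquad d=|V|=\operatorname{dist}(f,u).$$
Standard comparison in nonpositive curvature gives
$$\nabla V=\mathsf H\,df+\mathsf M\,du,\qquad\mathsf H=\mathsf H^T\ge I,\quad\mathsf HV=V,\quad\|\mathsf M\|_{\rm op}\le1.\tag{4.1}$$
For $\delta>0$ we study
$$\operatorname{div}P(df)=\delta V.\tag{4.2}$$

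Let $\varphi(0)=0$ and $\varphi'(\lambda)=\lambda/(\varepsilon+\sqrt{\varepsilon^2+\lambda^2})$. Put $F(Z)=\sum_j\varphi(\lambda_j)$. Then $F$ is smooth, $DF=P$, and (4.2) is the Euler–Lagrange equation of
$$\int_MF(df)+\tfrac\delta2d^2.$$

The sum of an even convex function over the singular values is a convex function of the matrix. Since $\varphi''>0$, we may apply this to $\varphi(\lambda)-\kappa\lambda^2$ on bounded intervals, with $\kappa$ small. So $D^2F$ is positive definite.

Along a geodesic homotopy with velocity $Y$, the differential $Z_r$ satisfies the Jacobi equation $Z''=\mathcal RZ$, where $\mathcal R=-R^N(\cdot,Y)Y\ge0$. Hence
$$\frac{d^2}{dr^2}F(Z_r)=D^2F(Z',Z')+\operatorname{tr}(\mathcal RZP^T)\ge(n-1)|Y|^2\min_jp_j\lambda_j\ge0.\tag{4.3}$$
The penalty is strictly convex. So at every solution the linearization of (4.2) is strongly elliptic, self-adjoint and invertible.

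**Lemma 4.1.** *There is $D$, independent of $\varepsilon$ and $\delta$, such that every solution of (4.2) satisfies*
$$d\le D,\qquad\int_M\langle P,df\rangle\le\int_M|du|_*.\tag{4.4}$$

*Proof.* Test (4.2) with $d^kV$, for real $k\ge0$. Where $d>0$, we have $\nabla(d^kV)=d^k(I+k\,e\otimes e)\nabla V$ with $e=V/d$. By (4.1),
$$\int d^k\langle P,df\rangle\le(k+1)\int d^kp_1|du|_* .$$
The case $k=0$ gives the second assertion.

With $\beta=(k+1)L$ we also get $\int d^k\varphi'(\lambda_1)(\lambda_1-\beta)\le0$. Since $\varphi'$ is increasing, $\varphi'(\lambda)(\lambda-\beta)\ge\varphi'(\beta)(\lambda-\beta)$. Therefore
$$\int d^k\lambda_1\le(k+1)L\int d^k.\tag{4.5}$$
Put $d_+=\max(d,1)$. Since $|\nabla d|\le\lambda_1+L$, the Sobolev inequality and (4.5) give
$$\|d_+^q\|_{n/(n-1)}\le Cq^2\|d_+^q\|_1\qquad(q\ge1).$$
Iterating with $q=(n/(n-1))^j$ yields $\sup d\le C\int d_+$.

It remains to bound $\int d$. Choose a bounded connected smooth domain $\Omega\subset\tilde M$ containing a fundamental domain $\Omega_0$ and its translates by a finite generating set of $\pi_1M$. The Poincaré inequality and (4.5) with $k=0$ give
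$$\iint_{\Omega\times\Omega}\operatorname{dist}(f(x),f(x'))\le C\int_\Omega\lambda_1\le C.$$
So some $y\in\tilde N$ has $\int_\Omega\operatorname{dist}(f,y)\le C$. For a generator $\gamma$, integrate
$$\operatorname{dist}(u_*(\gamma)y,y)\le\operatorname{dist}(y,f(x))+\operatorname{dist}(f(\gamma x),y)$$
over $\Omega_0$. This shows that the generators move $y$ by a bounded amount.

The set of such $y$ is bounded. Otherwise $u_*\pi_1M$ would fix a point of $\partial_\infty\tilde N$. But this group has finite index in $\pi_1N$, because the degree is nonzero, and a cocompact lattice in negative curvature fixes no point at infinity. Hence $\int d\le C$. ∎

Suppose from now on that
$$C_0D^2\delta\le\varepsilon.\tag{4.6}$$
For a solution we have $|X|\le\delta D$. By (4.1),
$$\langle S,\nabla X\rangle\ge\delta(s_1\lambda_1-L)\ge\delta(\mu_1-\varepsilon-L).$$
So (2.1) and (3.1) give the main inequality
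$$2\operatorname{div}(A\nabla\Theta)+C_0\langle A\nabla\Theta,\nabla\Theta\rangle\ge\mathcal E,\tag{4.7}$$
where
$$\mathcal E=\sum_{j\ne k}(1-c_jc_k)K_{jk}+W+\delta(\mu_1-2\varepsilon-2L).$$
In particular, $\mathcal E\le0$ at a maximum of $\Theta$.

**Lemma 4.2.** *If $f:\mathbb R^n\to\mathbb R^n$ is smooth, $Df$ is bounded and $\operatorname{div}P(Df)=0$, then $D^2f(0)=0$.*

*Proof.* We use a Green function argument familiar from the theory of harmonic maps and diagonal elliptic systems (see [G]).

On the space $X=0$, the form $Q$ is positive definite where $\nabla\Theta=0$. By compactness of the range of $Df$, there are $\kappa,C>0$ with
$$2\operatorname{div}(A\nabla\Theta)=Q\ge\kappa|D^2f|^2-C|\nabla\Theta|^2.$$
The matrix $A$ is uniformly elliptic. For large $K$, the bounded function $w=e^{K\Theta}$ therefore satisfies $\operatorname{div}(A\nabla w)\ge\kappa'|D^2f|^2$ with $\kappa'>0$.

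The Dirichlet Green function of $-\operatorname{div}(A\nabla\,\cdot\,)$ on $B_R$ with pole $0$ is at least $\kappa''|x|^{2-n}$ on $B_{R/2}$, uniformly in $R$ [GW]. Integrating against it and letting $R\to\infty$ gives
$$\int_{\mathbb R^n}|x|^{2-n}|D^2f|^2<\infty .$$
By dominated convergence, $R^{2-n}\int_{B_R}|D^2f|^2\to0$. By the Poincaré inequality,
$$\Phi(R):=\frac1{|B_R|}\int_{B_R}|Df-(Df)_{B_R}|^2\to0\qquad(R\to\infty).$$

The bounded map $Z=Df$ solves the uniformly elliptic quasilinear system $\operatorname{div}(D^2F(Z)DZ)=0$, whose coefficients are uniformly continuous in $Z$. For such systems, the Giusti–Miranda decay lemma ([GM]; [G, Ch. IV]) provides $\vartheta\in(0,1)$ and $\Phi_0>0$ such that $\Phi(R)<\Phi_0$ implies $\Phi(\vartheta R)\le\Phi(R)/2$. Iterate from $R=\vartheta^{-k}$ and let $k\to\infty$. We get $\Phi(1)=0$. ∎

**Proposition 4.3.** *Under (4.6), equation (4.2) has a smooth solution.*

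*Proof.* Call the given parameters $\varepsilon_0,\delta_0$, and put $\theta=\varepsilon_0\delta_0$. For $a\in[0,1/\varepsilon_0]$ consider
$$\operatorname{div}\Big(df\,\big[I+(I+a^2df^Tdf)^{1/2}\big]^{-1}\Big)=\theta V.$$
For $a>0$ this is (4.2) with $\varepsilon=1/a$ and $\delta=\theta a$, and (4.6) still holds. For $a=0$ it is the Euler–Lagrange equation of $\int\frac14|df|^2+\frac\theta2d^2$. This is solved by $f=u$, and its linearization is again invertible. By the implicit function theorem, the set of solvable parameters is open and contains $0$.

It suffices to give a priori estimates for $a$ in a compact subset of $(0,1/\varepsilon_0]$. Lemma 4.1 bounds $d$. At a maximum of $\Theta$, the inequality $\mathcal E\le0$ bounds $\mu_1$. So $\Theta$ is bounded above everywhere. Each factor $\varepsilon+\mu_j$ of $e^\Theta$ is at least $2\varepsilon$, so $df$ is bounded.

Suppose that $m_k=\max|\nabla df_k|\to\infty$ along a sequence of solutions with convergent parameters. Rescale both source and target by $m_k$, in normal coordinates at a maximum point and at its image. The rescaled maps have uniformly bounded gradients and locally uniformly bounded second derivatives. They solve strongly elliptic systems whose coefficients are consequently locally uniformly Lipschitz.

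By Schauder estimates, a subsequence converges in $C^2_{\rm loc}$ to a smooth entire solution of $\operatorname{div}P(Df)=0$ with bounded gradient and $|D^2f(0)|=1$. This contradicts Lemma 4.2. Hence $\nabla df$ is bounded, and Schauder estimates bound all higher derivatives. ∎

## 5. The volume inequality

Take $\delta=\varepsilon^{3/2}$. For small $\varepsilon$, condition (4.6) holds. Let $f_\varepsilon$ be a solution.

**Lemma 5.1.** *Consider a sequence $\varepsilon\to0$ and points $x_\varepsilon$ at which $\Theta$ is bounded below and $\mathcal E$ is bounded above. Along a subsequence, $\lambda_j\to\ell_j\in(0,\infty)$ for all $j$, and*
$$\lim\mathcal E\ge n(n-1)\Big(\big(\textstyle\prod_j\ell_j\big)^{2/n}-1\Big).$$
*Equality forces all $\ell_j$ to be equal.*

*Proof.* The upper bound on $\mathcal E$ gives $W\le C$ and $\mu_1\le C\varepsilon^{-3/2}$. If $\lambda_2\le\varepsilon$ along a subsequence, then
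$$e^\Theta\le2\mu_1(3\varepsilon)^{n-1}\le C\varepsilon^{n-5/2}\to0,$$
a contradiction. So eventually $\lambda_2>\varepsilon$, and $s_j\lambda_j\ge\mu_j/2$ for $j=1,2$.

The curvature of $N$ is bounded away from zero, so $W\le C$ gives $\mu_1\mu_2\le C$. In particular $\mu_2\le C$. Hence $e^\Theta\le2^n\prod\mu_j\le C\mu_n$, and $\mu_n$ is bounded below. It follows that $\mu_1$ is bounded above.

Thus $c_j\to0$ and $s_j\to1$. Pass to a subsequence along which the points, their images, the bases and the singular values converge. Then
$$\mathcal E\to\operatorname{scal}_g+\sum_{j\ne k}k_{jk}\ell_j\ell_k,$$
and (1.1) applies. ∎

Apply the lemma at maximum points of $\Theta$, where $\mathcal E\le0$. If $\limsup\max\Theta>0$, we obtain $\prod\ell_j=\lim e^\Theta>1$ and hence $\lim\mathcal E>0$, a contradiction. Therefore
$$|\det df_\varepsilon|\le e^\Theta\le1+o(1)\qquad\text{uniformly on }M.\tag{5.1}$$
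The degree formula now gives
$$|\deg f_0|\operatorname{vol}(N)\le\int_M|\det df_\varepsilon|\le(1+o(1))\operatorname{vol}(M).\tag{5.2}$$
This is the inequality in Theorem A.

## 6. The equality case

Assume $\operatorname{vol}(M)=|\deg f_0|\operatorname{vol}(N)$. We have no uniform Lipschitz bound for $f_\varepsilon$. Instead of passing to a limit of these maps, we use them to estimate $u$.

**Step 1: $g$ is Einstein.** Run the flow $\partial_tg=-2(\operatorname{Ric}+(n-1)g)$ for a short time. The function $\sigma=\operatorname{scal}+n(n-1)$ satisfies
$$\partial_t\sigma=\Delta\sigma+2|\operatorname{Ric}+(n-1)g|^2-2(n-1)\sigma,\qquad\frac d{dt}\operatorname{vol}=-\int\sigma .$$
So $\sigma\ge0$ is preserved. By §5 the volume cannot decrease. Hence $\sigma\equiv0$, and $\operatorname{Ric}_g=-(n-1)g$.

**Step 2: the singular values of $df_\varepsilon$ tend to $1$ in measure.** By (5.1) and (5.2), $e^\Theta\to1$ in $L^1$. Choose sets $M_\varepsilon$, with $\operatorname{vol}(M\setminus M_\varepsilon)\to0$, on which $\Theta\to0$ uniformly.

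Multiply (4.7) by $e^{C_0\Theta/2}$. The left side becomes a divergence, so
$$\int_Me^{C_0\Theta/2}\,\mathcal E\le0.$$
The weight is uniformly bounded, and $\mathcal E\ge-C$ everywhere. By Lemma 5.1, $\mathcal E\ge-o(1)$ on $M_\varepsilon$.

Fix $\eta>0$. By the equality statement in Lemma 5.1, for small $\varepsilon$ the function $\mathcal E$ is bounded below by a positive constant on $M_\varepsilon\cap\{\max_j|\lambda_j-1|\ge\eta\}$. So the measure of this set tends to zero, as claimed.

In particular $0\le\langle P,df_\varepsilon\rangle\to n$ in measure. Fatou's lemma and (4.4) give
$$n\operatorname{vol}(M)\le\int_M|du|_*.\tag{6.1}$$

**Step 3: comparison with a translate.** Give the unit tangent bundle $SM$ its Liouville measure, normalized so that each fibre has mass one. Fix a small $t\in(0,1)$ and write $f=f_\varepsilon$.

For $v\in S_xM$, let $v_t\in S_{x_t}M$ be its image under the geodesic flow. Working on universal covers, put
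$$a(v)=\operatorname{dist}(u(x),u(x_t))\le Lt,\qquad b(v)=\operatorname{dist}(f(x),f(x_t))\le b_0:=2D+L.$$
Join the maps $v\mapsto f(x)$ and $v\mapsto f(x_t)$ by the geodesic homotopy, with parameter $r\in[0,1]$. Let $Z_r$ be its differential on the horizontal space, identified with $T_xM$. Then $Z_0=df_x$ and $Z_1=df_{x_t}B$. Here $Bw=J(t)$, where $J$ is the Jacobi field with $J(0)=w$ and $J'(0)=0$. Thus
$$BB^T=I-t^2R^M(\cdot,v_t)v_t+O(t^3).$$
By (4.3), the quantity
$$\Gamma(v)=F(Z_1)-F(Z_0)-\langle P(Z_0),Z_0'\rangle=\int_0^1(1-r)\frac{d^2}{dr^2}F(Z_r)\,dr$$
is nonnegative. We bound its integral from above.

The map $Z_0'$ is the horizontal covariant derivative of $Y(v)=\exp_{f(x)}^{-1}f(x_t)$. Averaging over fibres commutes with this derivative. Writing $\bar Y$ for the average, we get
$$\int_{SM}\langle P,Z_0'\rangle=-\int_M\langle\delta V,\bar Y\rangle=O(\delta).$$

Next, $F(Z)=\operatorname{tr}\psi(ZZ^T)$, where $\psi'(y)=1/(2\varepsilon+2\sqrt{\varepsilon^2+y})$. The function $\psi$ is concave, and hence so is $\operatorname{tr}\psi$. This gives
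$$F(ZB)-F(Z)\le\tfrac12\langle Z^TP,BB^T-I\rangle .$$
The matrix $Z^TP$ is positive semidefinite. The Liouville measure is invariant, and by Step 1 the fibre average of $R^M(\cdot,v)v$ is $-\frac{n-1}nI$. Using (4.4), we obtain
$$\int_{SM}\Gamma\le\frac{(n-1)t^2}{2n}\int_M|du|_*+Ct^3+C\delta,\tag{6.2}$$
with $C$ independent of $t$ and $\varepsilon$.

**Step 4: a lower bound for $\Gamma$.** Fix $\eta\in(0,1)$. We claim that there is $\gamma>0$ with the following property. If $\varepsilon<\gamma$ and the singular values of $Z_0$ and $Z_1$ are within $\gamma$ of $1$, then
$$\Gamma\ge\min\{\tfrac12(1-\eta)(n-1)b^2,\ \gamma\}.\tag{6.3}$$

Otherwise take a sequence of counterexamples with $\gamma\to0$, so that $\Gamma\to0$. Work in parallel orthonormal frames. Norms of Jacobi fields in $\tilde N$ are convex, so $Z_r$ is uniformly bounded. Since $|Z_r''|\le Cb^2\le Cb_0^2$, the derivative $Z_r'$ is uniformly bounded too. The singular values of $Z_r$ are therefore at least $\frac12$ on a fixed interval $[0,r_*]$. By (4.3), $\Gamma\to0$ forces $b\to0$.

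Along a subsequence, $Z_r$ then converges in $C^1$ to an affine path between orthogonal matrices $O_0$ and $O_1$. Since $\varepsilon\to0$,
$$0=\lim\Gamma=n-n-\langle O_0,O_1-O_0\rangle=\tfrac12|O_1-O_0|^2 .$$
So the singular values of $Z_r$ tend to $1$ uniformly in $r$. Now (4.3) gives $\Gamma\ge(1-o(1))(n-1)b^2/2$, a contradiction. This proves the claim.

Choose $t$ so small that the singular values of $B$ are within $\gamma/2$ of $1$, and $(n-1)Ltb_0\le\gamma$. By Step 2, (6.3) holds outside a subset of $SM$ whose measure tends to zero with $\varepsilon$. We have $ab-a^2/2\le\min(b^2/2,\,Ltb_0)$, and $\Gamma\ge0$ everywhere. Hence, as $\varepsilon\to0$,
$$\int_{SM}\Gamma\ge(1-\eta)(n-1)\int_{SM}\big(ab-\tfrac12a^2\big)-o(1).\tag{6.4}$$

**Step 5: harmonicity.** Put $\Xi(v)=\exp^{-1}_{u(x)}u(x_t)$ and $\Lambda(x)=\exp^{-1}_{u(x)}f(x)$. Convexity of the distance on $\tilde N\times\tilde N$ gives
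$$ab\ge a^2-\langle\Xi(v),\Lambda(x)\rangle-\langle\Xi(-v_t),\Lambda(x_t)\rangle .$$
The last two terms have equal integrals, since $v\mapsto-v_t$ preserves the measure. Taylor expansion gives
$$\Xi(v)=t\,du(v)+\tfrac12t^2\nabla du(v,v)+O(t^3).$$
Because $u$ is harmonic, the fibre average of $\Xi$ is $O(t^3)$. Also $|\Lambda|\le D$. Therefore
$$\int_{SM}\big(ab-\tfrac12a^2\big)\ge\frac{t^2}{2n}\int_M|du|^2-Ct^3 .$$
Combine this with (6.2) and (6.4). Let $\varepsilon\to0$, divide by $t^2$, let $t\to0$, and finally let $\eta\to0$. We obtain
$$\int_M|du|^2\le\int_M|du|_*.\tag{6.5}$$
If $\ell_j$ are the singular values of $du$, then (6.1) and (6.5) give
$$\int_M\sum_j(\ell_j-1)^2=\int_M|du|^2-2\int_M|du|_*+n\operatorname{vol}(M)\le0.$$
So $u$ is a local isometry, and hence a Riemannian covering. This completes the proof of Theorem A. ∎

## 7. Applications

In Corollaries B and C we may pass to orientation covers. A homotopy equivalence lifts to these covers, and a harmonic map is a local isometry if its lift is.

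*Proof of Corollary B.* For the first statement, apply Theorem A to the identity map.

For the second, normalize $\operatorname{Ric}_h=-(n-1)h$. The manifold has no metric of nonnegative scalar curvature, since shrinking such a metric would contradict Theorem A. So every conformal class has a Yamabe minimizer $g$ with $\operatorname{scal}_g=-n(n-1)$. Its Yamabe constant is
$$-n(n-1)\operatorname{vol}(g)^{2/n}\le-n(n-1)\operatorname{vol}(h)^{2/n}.$$
The right side is the Yamabe constant of $[h]$. ∎

*Proof of Corollary C.* Normalize both Einstein constants to be $-(n-1)$. Apply Theorem A to the homotopy equivalence and to a homotopy inverse. The two volumes are then equal, so the harmonic representative is a Riemannian covering. It is an isomorphism on fundamental groups, and hence an isometry. ∎

*Proof of Theorem D.* We use two published results. Both hold for every $n\ge6$ and $\eta>0$.

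- **[FO, Theorem 1].** There are $n$-manifolds $M_1,M_2$ with sectional curvatures $\eta$-close to $-1$, not homotopy equivalent to locally symmetric spaces, and a homotopy equivalence $M_1\to M_2$ that is not homotopic to a PL homeomorphism.
- **[FOR]** (recalled in the proof of Theorem 3 of [FO]). There is a homeomorphism from a hyperbolic $n$-manifold $M_1'$ to a manifold $M_2'$ with sectional curvatures $\eta$-close to $-1$. It is not homotopic to a PL homeomorphism, but its lift to a double cover is homotopic to a diffeomorphism.

A diffeomorphism is homotopic to a PL homeomorphism of the Whitehead triangulations. By Corollary C, $M_1$ and $M_2$ therefore cannot both carry negatively curved Einstein metrics. At least one of them proves (1).

The manifold $M_1'$ does carry such a metric. By the same argument $M_2'$ does not, which proves (2). ∎

Part (2) shows that the existence of a negatively curved Einstein metric is not a homeomorphism invariant and does not descend from a double cover.

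Theorem 5 of [FO] gives, for $n>10$, some pinched metric whose Ricci flow does not converge smoothly to a negatively curved Einstein metric. On the manifolds of Theorem D, this convergence fails for every initial metric.
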